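\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem*{Cor}{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\title{Homeomorphisms and flows without periodic points on contractible, locally contractible compacta\thanks{{\em Mathematics Subject Classification}: 54H25, 55M20, 37C25, 54C55.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct a contractible compact metric space, with a basis of contractible open sets, that carries a flow without rest points or periodic orbits. Hence a contractible and locally contractible compactum need not have the fixed point property, even for homeomorphisms arbitrarily close to the identity. We deduce that neither the Lefschetz fixed point theorem nor the fixed point index extends from compact ANRs to locally contractible compacta.
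\end{abstract}

\centerline{{\bf 1. Introduction.}}

\medskip

The fixed point index produces periodic points by comparing local information, the indices of the iterates of a map, with global information, its Lefschetz numbers.

For planar homeomorphisms the local information is very rigid (\cite{CY}). Ruiz del Portal and Salazar discovered that this rigidity is lost in \(\R^3\). There the indices of the iterates at a Lyapunov stable fixed point can grow arbitrarily fast (\cite{RS1}), and they are subject only to Dold's congruences (\cite{RS2}). The global half of the theory is unaffected by such pathologies of the map. Indeed, the indices in \cite{RS1} are computed by applying the Lefschetz--Hopf theorem on certain quotient spaces, which are compact ANRs (absolute neighborhood retracts). This paper is about the limits of that global half. We ask whether local and global triviality of the space is enough to force a periodic point.

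Lefschetz proved his theorem for compact ANRs in \cite{Le}. In particular, a contractible compact ANR has the fixed point property. Global hypotheses alone do not suffice: Borsuk found an acyclic continuum with a fixed point free homeomorphism (\cite{B1}), and in 1953 Kinoshita found a contractible continuum without the fixed point property (\cite{Ki}). Neither space is locally contractible.

In finite dimension a compactum is an ANR if and only if it is locally contractible (\cite{B3}, Chapter V). In 1948 Borsuk showed that this equivalence fails in infinite dimension, even for contractible compacta (\cite{B2}, \cite{B3}). These results leave the following question.

\medskip

{\em Does every contractible and locally contractible compactum have the fixed point property?}

\medskip

As far as we know, it has been answered only under additional hypotheses, and always in the affirmative. Leray (\cite{Lr}), Begle (\cite{Be}) and Browder (\cite{Br}) treated spaces whose local acyclicity is coherent in all dimensions at once. Haver proved that a locally contractible metric space is an ANR if it is a countable union of finite dimensional compacta (\cite{Ha}). Cauty extended the Lefschetz theorem to locally equiconnected spaces, where the local contractions depend continuously on their centers (\cite{Ca}).

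We shall see that the answer is negative, in the strongest of the usual senses of local contractibility and for all the iterates at once. Call a semiflow or a flow \(\varphi\) {\em aperiodic} if \(\varphi^t(p)\ne p\) for every point \(p\) and every \(t>0\).

\begin{Thm}
There is a contractible compactum \(K\), with a basis of contractible open sets, that admits an aperiodic semiflow. In particular, \(K\) does not have the fixed point property.
\end{Thm}

\begin{Thm}
There is a contractible compactum \(X\), with a basis of contractible open sets, that admits an aperiodic flow \(\Phi\). In particular, there are homeomorphisms \(f:X\to X\), isotopic to the identity and arbitrarily close to it, such that \(Per(f)=\emptyset\).
\end{Thm}

It follows that periodic orbits can be erased at will without changing the Lefschetz numbers \(\Lambda(f^n)\).

\begin{Cor}
Let \(f\) be a homeomorphism of a compact polyhedron \(Y\) and let \(F\subset Y\) be a finite invariant set, possibly empty. There are a compactum \(Y'\) with a basis of contractible open sets, a homeomorphism \(f'\) of \(Y'\) and a homotopy equivalence \(\pi:Y'\to Y\) such that \(\pi f'=f\pi\) and \(\pi\) maps \(Per(f')\) bijectively onto \(F\). Lyapunov stable fixed points in \(F\) lift to Lyapunov stable fixed points.

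Consequently, on locally contractible compacta of finite homotopy type there is no fixed point index that vanishes in the absence of fixed points and whose total value is the Lefschetz number.
\end{Cor}

The idea of the construction is the following. A tank that fills at unit speed is a clock, which ticks whenever its level is an integer. To keep the level bounded, the tank has to be drained from time to time. The orders to drain it are the ticks of a slower tank, which is drained by a still slower one, and so on. Each tank also holds a list of orders for the near future, and the first part of this list is free. Near any given configuration there is a place in the list where a complete draining can be inserted without causing an overflow. Once this is done, all the slower tanks can be deformed at will. This gives local contractibility. The place depends on the configuration, and the resulting contractions do not fit together as they would in an ANR.

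Several ingredients are borrowed. Sparse markers, and functions that increase at unit speed along orbits except at rare times, are familiar from mean dimension theory (\cite{Li}). The level of a tank is given by the Lindley--Skorokhod reflection formula. The space \(K\) is an inverse limit with a set valued bonding map, as in \cite{IM}. Theorem 2 uses a version of the compactification of a mapping telescope by an inverse limit (\cite{CS}, \cite{Kr}).

For the history of the fixed point property and of the index we refer to the surveys \cite{Bi} and \cite{Fa}. A recent infinite dimensional counterexample of another kind, concerning coincidences of commuting maps of a compact convex set, is given in \cite{Te}.

\bigskip

\centerline{{\bf 2. Preliminary definitions and two basic examples.}}

\medskip

A {\em compactum} is a nonempty compact metrizable space. A space is {\em locally contractible} if every neighborhood \(U\) of a point contains a neighborhood of that point whose inclusion in \(U\) is null-homotopic. Having a basis of open sets that are contractible in themselves is a stronger property. Flows and semiflows are jointly continuous. We write \(a_+=\max\{a,0\}\).

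\medskip

\noindent{\bf 2.1 Signals.}

\medskip

Let \(0<L\le\infty\). A {\em signal} on \((0,L)\) is a measure, possibly zero, of the form
\[
z=\sum_i a_i\delta_{t_i},\qquad t_i\in(0,L),\quad 0<a_i\le 1,\quad |t_i-t_j|\ge 20\ \text{ for } i\ne j .
\]
We call \(t_i\) the {\em position} and \(a_i\) the {\em weight} of an atom. An atom of weight \(1\) is {\em full}. Terms of weight \(0\) in a formula are omitted.

The set \(\Sigma_L\) of signals is a compactum in the vague topology, defined by the continuous test functions with compact support in \((0,L)\). Atoms cannot merge, so \(z_n\to z\) if and only if the following two conditions hold. Every pair (position, weight) of \(z\) is a limit of such pairs of the \(z_n\), and every subsequential limit in \((0,L)\times(0,1]\) of pairs of the \(z_n\) is a pair of \(z\).

We shall use two consequences without further mention. Let \(G(t,a)\) be continuous, with \(G(t,0)=0\). If \(0\le G\le1\), then \(z\mapsto\sum G(t_i,a_i)\delta_{t_i}\) is continuous. If \(G\) vanishes for \(t=0\) and for \(t\ge T\), where \(T\le L\) is finite, then \(z\mapsto\sum G(t_i,a_i)\) is continuous. Both statements hold with parameters.

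\medskip

\noindent{\bf 2.2 The level of a tank.}

\medskip

A {\em state} is a pair \(\xi=(x,z)\in[0,\infty)\times\Sigma_\infty\). It represents a tank with initial level \(x\) that is filled at rate \(1\). An atom \(a_i\delta_{t_i}\) drains the tank at rate \(401(2a_i-1)_+\) during the time interval \([t_i-1,t_i]\). Thus {\em atoms of weight at most \(1/2\) have no effect}. Precisely, put
\[
d(t)=401\sum_i(2a_i-1)_+\,\mathrm{length}\big([t_i-1,t_i]\cap[0,t]\big)
\]
and define the {\em level} at time \(t\ge0\) by
\[
h_\xi(t)=\max\Big\{x+t-d(t),\ \max_{0\le s\le t}\big(t-s-d(t)+d(s)\big)\Big\}.
\]
The state after time \(t\) is
\[
\sigma^t\xi=(h_\xi(t),\sigma^tz),\qquad\text{where}\quad \sigma^tz=\sum_{t_i>t}a_i\delta_{t_i-t}.
\]
Both \(h_\xi(t)\) and \(\sigma^t\xi\) are continuous in \((t,\xi)\). Splitting the inner maximum at \(s=t\) gives \(h_{\sigma^t\xi}(u)=h_\xi(t+u)\), so \(\sigma\) is a semiflow. The next properties follow at once from this identity and the definition.

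\medskip

(H1) We have \(0\le h_\xi(t')\le h_\xi(t)+t'-t\) for \(t\le t'\). The value \(h_\xi(t)\) depends only on \(x\) and \(z|_{(0,t+1)}\).

(H2) The level does not increase if we decrease \(x\), increase weights or add atoms.

(H3) If there is a full atom at \(t\ge1\) and \(h_\xi(t-1)\le400\), then \(h_\xi(t)=0\).

(H4) On an interval where the draining rate is at most \(1/2\), the slope of \(h_\xi\) is \(1\) minus that rate, so it lies in \([1/2,1]\).

\medskip

\noindent{\bf 2.3 The output of a tank.}

\medskip

Let \(\theta:\R\to[0,1]\) be equal to \(1\) on \([-1,2]\), to \(0\) outside \((-2,3)\), and affine on the two remaining intervals. Let \(\chi:\R\to[0,1]\) be equal to \(0\) on \((-\infty,199]\), to \(1\) on \([200,\infty)\), and affine in between. For a state \(\xi\) and \(\tau>2\), put
\[
\alpha_\xi(\tau)=\Big(1-802\sum_i(2a_i-1)_+\,\theta(t_i-\tau)\Big)_+ .
\]
This function is continuous in \((\tau,\xi)\). The {\em output} of \(\xi\) is
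\[
E(\xi)=\sum_{\tau>2,\ h_\xi(\tau)\in\Z}\chi(20\tau)\,\alpha_\xi(\tau)\,\delta_{20\tau}.
\]
So the tank ticks at integer levels, it is silenced near the drainings, and its ticks are read on a time scale twenty times faster. All the atoms of \(E(\xi)\) lie in \((199,\infty)\).

\begin{Lem}
a) \(E(\xi)\) belongs to \(\Sigma_\infty\) and depends continuously on \(\xi\).

b) For every \(t\ge200\), \(E(\xi)\) has a full atom in \([t,t+140]\).

c) The restriction \(E(\xi)|_{(0,M)}\) depends only on \(x\) and \(z|_{(0,M/20+3)}\).

d) For \(t\ge0\), the signals \(E(\sigma^{t/20}\xi)\) and \(\sigma^tE(\xi)\) agree on \((200,\infty)\). Moreover, \(E(\sigma^{1/20}\xi)=\chi\cdot\sigma^1E(\xi)\).
\end{Lem}

\noindent{\bf Proof.} a) Suppose that \(h_\xi(\tau)\in\Z\) and \(\alpha_\xi(\tau)>0\). The atoms that act during \([\tau-1,\tau+1]\) lie in \([\tau-1,\tau+2]\), so they drain at a rate less than \(1/2\). By (H4), \(h_\xi\) is strictly increasing on \([\tau-1,\tau+1]\), with slope at most \(1\). It therefore takes no other integer value in \((\tau-1,\tau+1)\). This proves that the atoms of \(E(\xi)\) are at least \(20\) apart.

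Let \(\xi_n\to\xi\). Then \(h_{\xi_n}\to h_\xi\) and \(\alpha_{\xi_n}\to\alpha_\xi\) locally uniformly. For \(\tau\) as above, strict monotonicity and the intermediate value theorem give \(\tau_n\to\tau\) with \(h_{\xi_n}(\tau_n)=h_\xi(\tau)\). Hence each atom of \(E(\xi)\) is a limit of atoms of \(E(\xi_n)\), with convergent weights. Conversely, since \(\Z\) is closed, every subsequential limit of positive weight of atoms of \(E(\xi_n)\) is an atom of \(E(\xi)\).

b) Put \(\tau=t/20\). The interval \((\tau-2,\tau+10)\) contains at most one atom of \(z\). So there is \(\tau_0\in\{\tau,\tau+6\}\) such that \((\tau_0-2,\tau_0+4)\) contains none. On \([\tau_0,\tau_0+1]\) we have \(\alpha_\xi=1\), and \(h_\xi\) has slope \(1\), so it takes an integer value.

c) This follows from (H1) and the support of \(\theta\).

d) For \(\tau>2\) and \(u\ge0\) we have \(h_{\sigma^u\xi}(\tau)=h_\xi(\tau+u)\) and \(\alpha_{\sigma^u\xi}(\tau)=\alpha_\xi(\tau+u)\). Both claims follow, because \(\chi=1\) on \([200,\infty)\) and \(\chi(s+1)=1\) whenever \(\chi(s)>0\). \(\square\)

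\medskip

{\bf Example 1.} For the state \((0,0)\) the level is \(h(t)=t\) and the output is \(\sum_{n\ge10}\delta_{20n}\). The ticks are regular, but the level is unbounded.

\medskip

{\bf Example 2.} For the state \((0,\sum_{n\ge1}\delta_{20n})\) the level is \(20\)-periodic. The output consists of full atoms at the points \(20n\) such that \(n\ge10\) and \(n\) is congruent to one of \(2,\dots,17\) modulo \(20\). The level is now bounded, at the price of short silences.

\medskip

\noindent{\bf 2.4 Truncated states.}

\medskip

Put \(S=[0,400]\times\Sigma_{400}\). By (H1) and Lemma 1 c), an element \(\eta=(x,z)\) of \(S\) has a level \(h_\eta\) on \([0,399]\) and an output in \(\Sigma_{400}\), which we still denote by \(E(\eta)\). They depend continuously on \(\eta\), because restriction \([0,400]\times\Sigma_\infty\to S\) is a continuous surjection of compacta, hence a quotient map. Note that
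\begin{equation}\label{loc}
E(\eta)\in\Sigma_{400}\ \text{ depends only on } x \text{ and } z|_{(0,23)}.
\end{equation}

A signal in \(\Sigma_{400}\) has at most \(20\) atoms. The map
\[
(x,z)\longmapsto\Big(x,\ \Big(\sum_i a_i\,t_i^{\,j}(400-t_i)\Big)_{j=1}^{40}\Big)
\]
is continuous. It is injective by Vandermonde's determinant, since the difference of two signals has at most \(40\) atoms. We use it to regard \(S\) as a subspace of \(\R^{41}\).

We need two standard facts of real algebraic geometry (\cite{BCR}, Proposition 2.2.4 and Theorem 9.3.6). The first is the Tarski--Seidenberg theorem: a set defined by a first order formula over the ordered field \(\R\) is semialgebraic. The second is a consequence of the local conic structure: the intersection of a semialgebraic set with a small enough open ball centered at one of its points is contractible.

The level and the output of an element of \(S\) are first order definable in terms of \(x\), the positions and the weights. In particular, the condition \(h_\eta(\tau)\in\Z\) is a finite disjunction, because \(0\le h_\eta(\tau)\le420\) for \(\tau\le20\). We conclude:

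\begin{Lem}
A subset of \(S^n\) defined by a first order condition on the positions, weights, levels and outputs of its \(n\) coordinates has a basis of contractible open sets.
\end{Lem}

\bigskip

\centerline{{\bf 3. The construction of the spaces. Proof of the Theorems.}}

\medskip

\noindent{\bf Proof of Theorem 1.}

\medskip

{\bf Step 1. The space and the semiflow.} Let \(K\) be the set of sequences \(\xi=(\xi_0,\xi_1,\dots)\) of states \(\xi_k=(x_k,z_k)\) such that, for every \(k\),
\[
h_{\xi_k}\le400\ \text{ on }[0,\infty),\qquad z_k=E(\xi_{k+1})\ \text{ on }(200,\infty).
\]
This is a closed subset of the compactum \(([0,400]\times\Sigma_\infty)^{\mathbb N}\). By Lemma 1 d), the formula
\[
\varphi^t(\xi)=\big(\sigma^t\xi_0,\ \sigma^{t/20}\xi_1,\ \sigma^{t/20^2}\xi_2,\dots\big)
\]
defines a semiflow on \(K\).

Suppose that \(\varphi^t(\xi)=\xi\) with \(t>0\). Choose \(k\) such that \(u=t/20^k<20\). By Lemma 1 b), \(z_k\) has an atom. Since \(\sigma^uz_k=z_k\), it has another one at distance \(u\), which is impossible. So \(\varphi\) is aperiodic.

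\medskip

{\bf Step 2. A description by truncated states.} We claim that restricting all the signals to \((0,400)\) identifies \(K\) with the set of sequences \((\xi_k)\in S^{\mathbb N}\) such that, for every \(k\),

\medskip

(A) \(h_{\xi_k}\le400\) on \([0,399]\),

(B) \(z_k=E(\xi_{k+1})\) on \((200,400)\).

\medskip

By compactness, it suffices to show that such a sequence extends in exactly one way to a point of \(K\). Suppose that all the \(z_k\) have been extended to signals on \((0,M)\), where \(M\ge400\), with \(z_k=E(\xi_{k+1})\) on \((200,M)\). Since \((M+1)/20+3\le M\), all the outputs are determined on \((0,M+1)\). This prescribes the extension of each \(z_k\) to \((0,M+1)\). The extension is a signal: two atoms at distance less than \(20\) would lie both in \((0,M)\) or both in \((200,M+1)\). By induction we get unique extensions to \((0,\infty)\).

By Lemma 1 b), each \(z_k\) has a full atom in \([201,341]\). By (A) and (H3), it empties the tank. From then on there are full atoms with gaps at most \(141\), so the level stays at most \(141\). This proves the claim.

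From now on we regard \(K\) as a subset of \(S^{\mathbb N}\). Put
\[
\omega=(0,E(0,0))\in S,\qquad \bar\omega=(\omega,\omega,\dots).
\]
By (\ref{loc}), \(E(\omega)=E(0,0)\). Hence \(\bar\omega\in K\), and \(K\) is not empty.

If \(\xi\in K\), then every {\em tail} \((\xi_k,\xi_{k+1},\dots)\) belongs to \(K\). By (\ref{loc}), we have the following replacement rule.

\medskip

(R) {\em We stay in \(K\) if we replace the tail \((\xi_k,\xi_{k+1},\dots)\) by any point of \(K\) whose first state has the same initial level as \(\xi_k\) and the same signal on \((0,23)\).}

\medskip

{\bf Step 3. Detaching the first tank.} Call \((x,\beta)\in S\) {\em safe} if \(\beta\) has no atoms beyond \(100\) and there is \(t_0\in[0,100]\) such that the level is at most \(400\) on \([0,t_0]\) and vanishes at \(t_0\). In that case every \((x,z)\in S\) with \(z\ge\beta\) satisfies (A), by (H2) and (H1). In particular, for {\em every} \(\zeta=(\zeta_0,\zeta_1,\dots)\in K\), the sequence
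\[
J(x,\beta;\zeta)=\big((x,\beta+E(\zeta_0)),\ \zeta_0,\ \zeta_1,\dots\big)
\]
belongs to \(K\).

Let \(\xi\in K\) have first state \((x,z)\), and let \((x,\beta)\) be safe with \(\beta\le z\). We define a path in \(K\), starting at \(\xi\), in two parts. In the first part only the first signal moves:
\[
(1-\lambda)z+\lambda(\beta+\chi z),\qquad 0\le\lambda\le1 .
\]
These measures lie between \(\beta\) and \(z\) and agree with \(z\) on \((200,400)\). So they are signals, and (A) and (B) hold.

For the second part, write \(\varphi^\lambda(\xi)=((x^\lambda,z^\lambda),\xi_1^\lambda,\xi_2^\lambda,\dots)\) and take
\[
\big((x,\beta+\chi z^\lambda),\ \xi_1^\lambda,\ \xi_2^\lambda,\dots\big),\qquad0\le\lambda\le1 .
\]
The atoms of \(\beta\) and those of \(\chi z^\lambda\) are more than \(20\) apart, and again (A) and (B) hold. By Lemma 1 d), \(\chi z^1=E(\xi_1^1)\). So the path ends at \(J(x,\beta;\zeta)\), where \(\zeta=(\xi_1^1,\xi_2^1,\dots)\).

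We call this the {\em detaching path}. It depends continuously on \((\xi,\beta)\).

\medskip

{\bf Step 4. \(K\) is contractible.} Given \(\xi\in K\), decrease \(x_0\) linearly to \(0\). By (H2) we stay in \(K\). Then follow the detaching path for the safe pair \((0,0)\). This gives a homotopy \(H\) from the identity to a map \(J_0\rho\), where \(J_0(\zeta)=J(0,0;\zeta)\) and \(\rho:K\to K\) is continuous. Consequently \(J_0^nH_\lambda\rho^n\) is a homotopy from \(J_0^n\rho^n\) to \(J_0^{n+1}\rho^{n+1}\), with values in \(J_0^n(K)\).

The first state of \(J_0(\zeta)\) has initial level \(0\) and no atoms in \((0,23)\). By (\ref{loc}), the first state of \(J_0^2(\zeta)\) is \(\omega\). Therefore the first \(n-1\) coordinates of every point of \(J_0^n(K)\) are equal to \(\omega\), and these sets shrink to \(\bar\omega\).

Run the \(n\)-th homotopy during \([1-2^{-n},1-2^{-n-1}]\), for \(n\ge0\), and take the value \(\bar\omega\) at time \(1\). We obtain a contraction
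\[
C:K\times[0,1]\to K,\qquad C(\xi,0)=\xi,\quad C(\xi,1)=\bar\omega .
\]

{\bf Step 5. \(K\) has a basis of contractible open sets.} Let \(U\) be a neighborhood of a point \(\xi^*\in K\). Choose \(k\ge1\) and an open set \(O\subset S^k\) such that
\[
\xi^*\in\{\xi\in K:(\xi_0,\dots,\xi_{k-1})\in O\}\subset U .
\]

\noindent{\bf Claim.} {\em There are an open neighborhood \(V_0\) of \(\xi^*\), a continuous map \(\beta:V_0\to\Sigma_{400}\) and a homotopy \(G_\lambda:V_0\to V_0\) from the identity to the map
\[
r(\xi)=\big(\xi_0,\dots,\xi_{k-1},\ (x_k,\beta(\xi)+E(\omega)),\ \omega,\ \omega,\dots\big),
\]
such that \(rG_\lambda=r\) for all \(\lambda\). Moreover, \(V_0\) and \(\beta\) are defined by first order conditions on \(\xi_k\).}

\medskip

Let us see first that the Claim finishes the proof. It gives \(rr=r\), so \(r\) retracts \(V_0\) onto \(D=\{\xi\in V_0:r(\xi)=\xi\}\). All the coordinates of index greater than \(k\) of a point of \(D\) are equal to \(\omega\). Thus \(D\) can be regarded as a subset of \(S^{k+1}\), and Lemma 2 applies to it.

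Take a contractible open neighborhood \(W\) of \(r(\xi^*)\) in \(D\) whose points have their first \(k\) coordinates in \(O\). Then \(V=r^{-1}(W)\) is open in \(K\), and \(\xi^*\in V\subset U\). Since \(rG_\lambda=r\), the homotopy \(G\) deforms \(V\), inside itself, into \(W\subset V\). So \(V\) is contractible.

\medskip

To prove the Claim, we begin with a preliminary deformation of \(V_0\). It changes only \(z_k\), and only inside \((25,95)\), so it preserves (B) for every index. It will leave \(\beta\) unchanged, and at its end
\begin{equation}\label{goal}
(x_k,\beta)\ \text{ is safe, and } z_k \text{ agrees with } \beta \text{ up to and including the last atom of }\beta .
\end{equation}
There are two cases.

\medskip

{\em Case 1: \(z_k^*\) has an atom at some \(t^*\in[30,90]\).} Put \(I=(t^*-5,t^*+5)\). Let \(V_0\) be the open set of those \(\xi\in K\) for which \(z_k\) has an atom in \(I\). This atom is unique, and its position \(t(\xi)\) and its weight are continuous on \(V_0\). The other atoms stay away from \(I\). Define
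\[
\beta(\xi)=z_k|_{(0,t(\xi))}+\delta_{t(\xi)} .
\]
The preliminary deformation raises the weight of the atom linearly to \(1\). It preserves (A), by (H2). It stays in \(V_0\) and does not change \(\beta\). At its end (\ref{goal}) holds, by (H3).

\medskip

{\em Case 2: \(z_k^*\) has no atom in \([30,90]\).} Then the tank is not drained during \([30,89]\), so \(h_{\xi_k^*}(30)\le341\). Put \(I=(55,65)\). Let \(V_0\) be the set of those \(\xi\in K\) such that
\[
h_{\xi_k}(30)<360,\quad\text{and all the atoms of }z_k\text{ in }[30,90]\setminus I\text{ have weight}<1/4 .
\]
It is open, because \([30,90]\setminus I\) is compact. Put \(c(t)=\frac15\,\mathrm{dist}(t,[35,85])\) and, for \(z_k=\sum a_i\delta_{t_i}\), define
\[
\beta(\xi)=\sum_{t_i<35}\min\{a_i,c(t_i)\}\,\delta_{t_i}+\delta_{60}.
\]
The preliminary deformation consists of four linear moves.

\medskip

i) Lower the weight \(a\) of each atom \(a\delta_t\) to
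\[
\min\big\{a,\ \max\{c(t),\,2a-\tfrac12\}\big\}.
\]
Nothing changes if \(t\notin(30,90)\) or if \(a\ge1/2\), so the level is unaffected. For \(t\notin I\) the new weight is \(\min\{a,c(t)\}\). After this move the restriction of \(z_k\) to \([35,85]\) has the form \(b\delta_t\), with \(t\in I\) and \(0\le b\le1\). The weight \(b\) is a continuous function of \(\xi\in V_0\), and so is \(t\) where \(b>0\). All the other atoms are at distance more than \(20\) from \(I\).

ii) Move this atom from \(t\) to
\[
t'=60+\min\{1,2b\}\,(t-60).
\]
It moves only if \(b<1/2\), so the level is again unaffected. Setting \(t'=60\) when \(b=0\) makes \(t'\) a continuous function on all of \(V_0\).

iii) Raise the weight at \(t'\) from \(b\) to \(1\). This preserves (A), by (H2).

iv) Move the full atom from \(t'\) to \(60\). The level does not change on \([0,30]\), and it is less than \(360+35\) on \([30,65]\). So the atom empties the tank wherever it lies in \(I\), and (A) holds throughout.

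\medskip

These moves stay in \(V_0\) and do not change \(\beta\). At their end (\ref{goal}) holds.

\medskip

In both cases we now apply the detaching path, for the safe pair \((x_k,\beta)\), to the tail \((\xi_k,\xi_{k+1},\dots)\). It leads to a tail \(J(x_k,\beta;\zeta)\). We continue with the tails
\[
J\big(x_k,\beta;C(\zeta,\lambda)\big),\qquad0\le\lambda\le1 .
\]
By (\ref{goal}), these last two deformations change neither \(x_k\) nor the part of \(z_k\) up to and including its full atom in \(I\). They increase no weight of \(z_k\) in \((0,199]\). So they stay in \(K\), by (R), they stay in \(V_0\), and they do not change \(\beta\).

The whole deformation fixes \(\xi_0,\dots,\xi_{k-1}\), \(x_k\) and \(\beta\), and it ends at \(r(\xi)\). This proves the Claim and the theorem. \(\square\)

\bigskip

\noindent{\bf Proof of Theorem 2.}

\medskip

We shall use only the statement of Theorem 1. We keep the notation \(K\), \(\varphi\), \(C\) and \(\bar\omega\). The space \(X\) will be a compactification of \(K\times K\times\R\), with a copy of the space of full orbits of \(\varphi\) at each end.

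For \(s\in[-\infty,\infty]\), an {\em orbit born at} \(s\) is a map \(\gamma:\{t\in\R:t\ge s\}\to K\) such that \(\gamma(t+u)=\varphi^u(\gamma(t))\) for \(u\ge0\). We write \(s=s(\gamma)\). The only orbit born at \(+\infty\) is the empty one. Let \(\mathcal O\) be the set of all these orbits.

Embed \(K\) in \(\ell^2\). Put \(\hat\gamma(t)=\min\{1,t-s\}\gamma(t)\) for \(t>s\) and \(\hat\gamma(t)=0\) for \(t\le s\). The injection \(\gamma\mapsto(s(\gamma),\hat\gamma)\) into \([-\infty,\infty]\times C(\R,\ell^2)\), where the second factor has the compact-open topology, makes \(\mathcal O\) a metrizable space. Since \(\varphi\) is continuous and \(K\) is compact,
\begin{equation}\label{conv}
\gamma_n\to\gamma\iff s(\gamma_n)\to s(\gamma)\ \text{ and }\ \gamma_n(t)\to\gamma(t)\ \text{ for every } t>s(\gamma).
\end{equation}

The space \(\mathcal O\) is compact. Indeed, given a sequence \(\gamma_n\), we may assume that \(s(\gamma_n)\to s\). If \(s=+\infty\), the sequence converges. If \(s\) is finite, pass to a subsequence whose initial points converge. If \(s=-\infty\), pass to a subsequence such that \(\gamma_n(-m)\) converges for every \(m\in\mathbb N\).

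The map that sends \((\xi,s)\) to the orbit born at \(s\) with initial point \(\xi\) is a continuous proper bijection from \(K\times\R\) onto the set of orbits with finite birth time. So it is a homeomorphism. The translations \((T^u\gamma)(t)=\gamma(t+u)\), \(u\in\R\), form a flow on \(\mathcal O\), and \(s(T^u\gamma)=s(\gamma)-u\). Define
\[
X=\{(\gamma,\gamma')\in\mathcal O\times\mathcal O:\ s(\gamma')=-s(\gamma)\},\qquad
\Phi^u(\gamma,\gamma')=(T^u\gamma,T^{-u}\gamma').
\]
Then \(X\) is a compactum and \(\Phi\) is a flow on it. On \(X\) we write \(s=s(\gamma)\). At a periodic point or a rest point we would have \(s=\pm\infty\), and one of \(\gamma,\gamma'\) would be a periodic or constant full orbit of \(\varphi\). Hence \(\Phi\) is aperiodic.

The open subset of \(X\) where \(s\) is finite is homeomorphic to \(K\times K\times\R\), with coordinates \((\xi,\eta,s)=(\gamma(s),\gamma'(-s),s)\). So it has a basis of contractible open sets. Interchanging \(\gamma\) and \(\gamma'\) is a homeomorphism of \(X\) that reverses the sign of \(s\). It is therefore enough to study the end \(s=-\infty\). We use two deformations of the set \(\{s<+\infty\}\).

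\medskip

(D1) Replace \(\eta\) by \(C(\eta,\lambda)\), and leave the points with \(s=-\infty\) fixed. This is continuous, because \(\gamma'\) tends to the empty orbit as \(s\to-\infty\), whatever \(\eta\) is.

(D2) Let \(a\in\R\), and consider the points with \(\eta=\bar\omega\) or \(s=-\infty\). For \(u\) running from \(-\infty\) to \(a\), replace \(\gamma\) by its restriction to the times \(t\ge\max\{s,u\}\), and replace \(\gamma'\) by the orbit born at \(-\max\{s,u\}\) with initial point \(\bar\omega\). For \(u=-\infty\) this is understood to be the identity. It is continuous by (\ref{conv}).

\medskip

For \(a\in\R\), \(\varepsilon>0\) and a contractible open set \(W\subset K\), consider the open set
\[
U(a,\varepsilon,W)=\big\{(\gamma,\gamma')\in X:\ s<a+\varepsilon,\ \ \gamma(\max\{s,a\})\in W\big\}.
\]
The deformation (D1), followed by (D2), moves this set inside itself into its contractible subset \(W\times\{\bar\omega\}\times[a,a+\varepsilon)\). So \(U(a,\varepsilon,W)\) is contractible.

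Let \(\gamma^*\) be born at \(-\infty\). For each \(m\ge1\), choose a contractible open neighborhood \(W_m\) of \(\gamma^*(-m)\) such that \(\varphi^u(W_m)\) has diameter less than \(1/m\) for \(0\le u\le2m\). If \((\gamma_m,\gamma_m')\in U(-m,1/m,W_m)\) and \(t\) is fixed, then, for large \(m\), the point \(\gamma_m(t)\) is within \(1/m\) of \(\gamma^*(t-\varepsilon_m)\) for some \(\varepsilon_m\in[0,1/m)\). By (\ref{conv}), \(\gamma_m\to\gamma^*\). Thus the sets \(U(-m,1/m,W_m)\) form a basis of neighborhoods of \((\gamma^*,\emptyset)\), and \(X\) has a basis of contractible open sets.

It remains to contract \(X\). On \(\{s\le0\}\), apply (D1) with \(\lambda\min\{1,|s|\}\) in place of \(\lambda\). Then apply (D2), with \(a=-1\), on \(\{s\le-1\}\), leaving the other points fixed. Both deformations fix \(\{s=0\}\), so they can be combined with the symmetric ones on \(\{s\ge0\}\). This deforms \(X\) into \(K\times K\times[-1,1]\), which is contractible.

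The homeomorphisms in the statement are the maps \(\Phi^t\) for small \(t>0\). \(\square\)

\bigskip

\noindent{\bf Proof of the Corollary.}

\medskip

Let \(Y'\) be the compactum obtained from \(Y\times X\) by collapsing each set \(\{p\}\times X\), \(p\in F\), to a point \(p'\). Let \(\pi\) be induced by the first projection and let \(f'\) be induced by \(f\times\Phi^1\). The periodic points of \(f'\) are exactly the points \(p'\). A contraction of \(X\), applied in every fiber, shows that \(\pi\) is a homotopy equivalence.

Away from the points \(p'\), the space \(Y'\) is an open subset of \(Y\times X\). At \(p'\), the sets \(\pi^{-1}(W)\), where \(W\) is a small open conical neighborhood of \(p\), form a basis of neighborhoods. The radial contraction of \(W\) contracts each of them. The same description of the neighborhoods of \(p'\) shows that Lyapunov stability is preserved.

Finally, \(\Lambda((f')^n)=\Lambda(f^n)\) for every \(n\), in singular or \v Cech homology. Taking \(F=\emptyset\) and \(\Lambda(f)\ne0\) gives the last assertion. \(\square\)

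\bigskip

\noindent{\bf Final Remarks.}

\medskip

i) By the Lefschetz theorem, \(K\) and \(X\) are not ANRs. By \cite{Ha}, no space as in Theorem 1 can be finite dimensional, or even a countable union of finite dimensional compacta. By \cite{Ca}, no such space can be locally equiconnected.

\medskip

ii) The space \(X\) is not a cell-like image of the Hilbert cube \(Q\). If \(q:Q\to X\) were a surjection with acyclic fibers, then \(y\mapsto q^{-1}(\Phi^1(q(y)))\) would be an upper semicontinuous map of \(Q\) with compact acyclic values. Such a map has a fixed point by the theorem of Eilenberg and Montgomery (\cite{EM}), and this would give a fixed point of \(\Phi^1\).

\medskip

iii) The flow \(\Phi\) has an attractor and a repeller, so it is far from being minimal. We do not know whether a contractible, locally contractible compactum with more than one point can carry a minimal flow or a minimal homeomorphism.

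\begin{thebibliography}{99}

\bibitem{Be} E. G. Begle, {\em A fixed point theorem}, Ann. of Math. 51 (1950), 544--550.

\bibitem{Bi} R. H. Bing, {\em The elusive fixed point property}, Amer. Math. Monthly 76 (1969), 119--132.

\bibitem{BCR} J. Bochnak, M. Coste, M.-F. Roy, {\em Real Algebraic Geometry}, Springer, 1998.

\bibitem{B1} K. Borsuk, {\em Sur un continu acyclique qui se laisse transformer topologiquement en lui m\^eme sans points invariants}, Fund. Math. 24 (1935), 51--58.

\bibitem{B2} K. Borsuk, {\em Sur un espace compact localement contractile qui n'est pas un r\'etracte absolu de voisinage}, Fund. Math. 35 (1948), 175--180.

\bibitem{B3} K. Borsuk, {\em Theory of Retracts}, PWN, Warsaw, 1967.

\bibitem{Br} F. E. Browder, {\em On the fixed point index for continuous mappings of locally connected spaces}, Summa Brasil. Math. 4 (1960), 253--293.

\bibitem{Ca} R. Cauty, {\em R\'etractes absolus de voisinage alg\'ebriques}, Serdica Math. J. 31 (2005), 309--354.

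\bibitem{CS} T. A. Chapman, L. C. Siebenmann, {\em Finding a boundary for a Hilbert cube manifold}, Acta Math. 137 (1976), 171--208.

\bibitem{EM} S. Eilenberg, D. Montgomery, {\em Fixed point theorems for multi-valued transformations}, Amer. J. Math. 68 (1946), 214--222.

\bibitem{Fa} E. Fadell, {\em Recent results in the fixed point theory of continuous maps}, Bull. Amer. Math. Soc. 76 (1970), 10--29.

\bibitem{Ha} W. E. Haver, {\em Locally contractible spaces that are absolute neighborhood retracts}, Proc. Amer. Math. Soc. 40 (1973), 280--284.

\bibitem{IM} W. T. Ingram, W. S. Mahavier, {\em Inverse limits of upper semi-continuous set valued functions}, Houston J. Math. 32 (2006), 119--130.

\bibitem{Ki} S. Kinoshita, {\em On some contractible continua without fixed point property}, Fund. Math. 40 (1953), 96--98.

\bibitem{Kr} J. Krasinkiewicz, {\em On a method of constructing ANR-sets. An application of inverse limits}, Fund. Math. 92 (1976), 95--112.

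\bibitem{CY} P. Le Calvez, J.-C. Yoccoz, {\em Un th\'eor\`eme d'indice pour les hom\'eomorphismes du plan au voisinage d'un point fixe}, Ann. of Math. 146 (1997), 241--293.

\bibitem{Le} S. Lefschetz, {\em On the fixed point formula}, Ann. of Math. 38 (1937), 819--822.

\bibitem{Lr} J. Leray, {\em Sur la forme des espaces topologiques et sur les points fixes des repr\'esentations}, J. Math. Pures Appl. 24 (1945), 95--167.

\bibitem{Li} E. Lindenstrauss, {\em Mean dimension, small entropy factors and an embedding theorem}, Publ. Math. IH\'ES 89 (1999), 227--262.

\bibitem{RS1} F. R. Ruiz del Portal, J. M. Salazar, {\em Indices of the iterates of \(\R^3\)-homeomorphisms at Lyapunov stable fixed points}, J. Differential Equations 244 (2008), 1141--1156.

\bibitem{RS2} F. R. Ruiz del Portal, J. M. Salazar, {\em Realization of all Dold's congruences with stability}, J. Differential Equations 249 (2010), 989--1013.

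\bibitem{Te} F. Temur, {\em A counterexample to Horn's coincidence conjecture}, arXiv:2609.06247 (2026).

\end{thebibliography}

\end{document}
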